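# Exactly two solutions for the Gelfand problem on planar domains with two axes of symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Dirichlet problem for $-\Delta u=\lambda e^u$ has exactly two solutions for every $0<\lambda<\lambda^*$ on each bounded planar domain that is Steiner symmetric about two distinct lines. This includes all rectangles, all ellipses, and all convex domains with two axes of symmetry. The larger solution is nondegenerate and has Morse index one. Earlier global results confined the mass $\lambda\int e^u$ to $[0,8\pi]$ and so excluded elongated domains. The proof builds a holomorphic vector field from two solutions and shows that its derivative has positive real part.

## 1. Introduction

Let $\Omega\subset\mathbb R^2=\mathbb C$ be a bounded domain. The Liouville–Bratu–Gelfand problem is

$$-\Delta u=\lambda e^u\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega, \tag{1}$$

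where $\lambda>0$ and $u\in C^2(\Omega)\cap C(\overline\Omega)$. The *mass* of a solution is $m(u)=\lambda\int_\Omega e^u$.

On a disc all solutions are radial [GNN] and explicit. They form a curve with one turning point $\lambda^*$, and there are exactly two for each $\lambda<\lambda^*$. On dumbbells there can be more [EGP]. Bartolucci and Jevnikar [BJ] single out as a basic unanswered question which domains have the same diagram as the disc. To my knowledge this has been open even for general rectangles and ellipses.

### Previous results

* Crandall and Rabinowitz [CR] proved that there are at least two solutions for $0<\lambda<\lambda^*$.
* A domain is *of first kind* if no solution has mass $8\pi$, and *of second kind* otherwise. On domains of first kind, the branch starting at $(0,0)$ has exactly one turning point. This is due to Suzuki [Su], with extensions in [CCL, BL]. Bartolucci and Jevnikar [BJ] parametrized that branch by the mean field energy. These proofs use an isoperimetric spectral estimate that needs $m\le8\pi$.
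* On symmetric domains, Holzmann and Kielhöfer [HK] proved that all solutions lie on one curve parametrized by $\max u$; see also [DGP]. This does not count the turning points. Combined with [Su], it gives exact multiplicity on symmetric domains of first kind.

Long rectangles are of second kind [CCL], as is every convex domain with large isoperimetric ratio [BD]. I know of no domain of second kind on which the number of solutions had been determined for all $\lambda$.

Uniqueness for $-\Delta u=u^p$ on convex planar domains was recently proved in [CLPZZ, BCDT]. Those proofs use homogeneity and power concavity. For (1), even the minimal solution on a convex domain can have nonconvex superlevel sets [Zh].

### Results

A domain is *Steiner symmetric* about a line $\ell$ if each line perpendicular to $\ell$ meets it in the empty set or in an interval centred on $\ell$.

**Theorem 1.** *Let $\Omega$ be a bounded planar domain that is Steiner symmetric about two distinct lines. There is $\lambda^*\in(0,\infty)$ with the following properties.*

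1. *Problem (1) has exactly two solutions $u_\lambda<u^\lambda$ for $0<\lambda<\lambda^*$, exactly one for $\lambda=\lambda^*$, and none for $\lambda>\lambda^*$.*
2. *The solution $u^\lambda$ is nondegenerate and has Morse index one in $H_0^1(\Omega)$.*
3. *We have $\frac{d}{d\lambda}\max u^\lambda<-1/\lambda$. All solutions form one real-analytic curve, parametrized by $M=\max u\in(0,\infty)$. The function $\lambda(M)$ has exactly one critical point, a nondegenerate maximum.*

No convexity, boundary regularity or bound on the mass is assumed. Symmetry is essential to the proof, and I do not settle the case of general convex domains.

The energy parametrization of [BJ] cannot extend to this class of domains.

**Proposition 2.** *On $(-L,L)\times(-1,1)$ with $L$ large, the mean field energy $\mathbb E(u)=\int|\nabla u|^2/(2m(u)^2)$ is not monotone along the solution curve.*

### The method and its sources

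The starting point is the paper of Kourou and Roth [KR] on spherically convex maps. Write $f^\sharp=|f'|/(1+|f|^2)$. They observe that $h_f=1+x\cdot\nabla\log f^\sharp$ solves the linearized Liouville equation. Following Mejía and Pommerenke [MP], they then replace $\bar f$ by a second holomorphic function. This produces a function with positive real part, whose positivity they integrate to get global estimates.

We use the same two steps. For a holomorphic vector field $Y$ put

$$J_Y[u]=Y\cdot\nabla u+2\operatorname{Re}Y',$$

where the dot is the Euclidean product. If $u=2\log f^\sharp$, this solves the linearized equation, and $J_z[u]=2h_f$. Given a second solution $v=2\log g^\sharp$, we replace $\bar f$ by $-1/g$ in the formula for $1/f^\sharp$. Up to sign, the result is

$$X=\frac{f-g}{\sqrt{f'g'}}.$$

On a disc, $X$ is a multiple of $z$. The main new fact is that $\operatorname{Re}X'>0$ on symmetric domains (Proposition 9). The multiplier $J_X$ then rules out both a third solution and a kernel.

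Proposition 9 uses the absolute-value argument of Perron–Frobenius theory. The nodal argument in Lemma 5 follows [Da, HK, DGP].

## 2. Preliminaries

For a solution $u$ put

$$Q_u(\psi)=\int_\Omega\big(|\nabla\psi|^2-\lambda e^u\psi^2\big),\qquad\psi\in H_0^1(\Omega).$$

Let $\mu_1(u)<\mu_2(u)\le\cdots$ be the Dirichlet eigenvalues of $-\Delta-\lambda e^u$. We call $u$ *unstable* if $\mu_1(u)<0$.

Let $C_0(\Omega)$ denote the continuous functions on $\overline\Omega$ that vanish on $\partial\Omega$. Every boundary point of a bounded simply connected planar domain is regular, and the Green function is dominated by a logarithmic kernel. Hence the Green operator $T$ maps $L^2$ into $H_0^1\cap C_0$ and is compact into $C_0$. Solutions of (1) are the zeros of the real-analytic map $(\lambda,u)\mapsto u-\lambda Te^u$ on $\mathbb R\times C_0$. They are positive, real-analytic in $\Omega$, and belong to $H_0^1$.

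### 2.1. Classical facts

The next lemma is classical [CR]. We recall the proof to show that it needs no boundary regularity.

**Lemma 3.** *Let $\Omega$ be bounded and simply connected. There is $\lambda^*\in(0,\infty)$ such that (1) is solvable exactly for $\lambda\le\lambda^*$. Moreover:*

* *(a) For $\lambda\le\lambda^*$ there is a minimal solution $u_\lambda$, and $\mu_1(u_\lambda)\ge0$. Every other solution is strictly larger and unstable.*
* *(b) For $\lambda<\lambda^*$ we have $\mu_1(u_\lambda)>0$, and there is a second solution.*
* *(c) At $\lambda^*$ the solution $u^*$ is unique and $\mu_1(u^*)=0$. The nearby solutions form an analytic curve $(\lambda(s),u(s))$ with $u'(0)>0$, $\lambda'(0)=0$ and $\lambda''(0)<0$.*

*Proof.* If there is a bounded nonnegative supersolution, monotone iteration from $0$ gives a minimal solution below it. A supersolution exists for small $\lambda$. Testing with the first Dirichlet eigenfunction excludes large $\lambda$. So the admissible parameters form a bounded interval; let $\lambda^*$ be its right endpoint.

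Let $\varphi>0$ be the first eigenfunction at $u_\lambda$. If $\mu_1(u_\lambda)<0$, then $u_\lambda-\varepsilon\varphi$ is a nonnegative supersolution for small $\varepsilon>0$, contradicting minimality. If $u$ is another solution, then $y=u-u_\lambda>0$ and

$$Q_u(y)=\lambda\int e^u(1-e^{-y}-y)\,y<0.$$

More generally, let $u\ne u_\lambda$ solve (1) with a parameter $\lambda'\ge\lambda$. Then $y=u-u_\lambda>0$ satisfies $-\Delta y-\lambda e^{u_\lambda}y>0$, and testing with $\varphi$ gives $\mu_1(u_\lambda)>0$.

For $u=u_\lambda$, combine $Q_u(e^u-1)\ge0$ with (1) tested against $e^{2u}-1$. This gives $\int e^{3u}\le4\int e^{2u}$. So the minimal solutions are uniformly bounded, and they increase to a solution at $\lambda^*$. The implicit function theorem forces $\mu_1(u_{\lambda^*})=0$, and the preceding paragraph gives uniqueness. Lyapunov–Schmidt reduction gives the curve in (c), with

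$$u'(0)=\varphi,\qquad\lambda''(0)=-\lambda^*\frac{\int e^{u^*}\varphi^3}{\int e^{u^*}\varphi}.$$

Finally let $\lambda<\lambda^*$, $\rho=\lambda e^{u_\lambda}$ and $R(s)=e^s-1-s-s^2/2$. On $H_0^1$ consider

$$I(y)=\frac12\int\big(|\nabla y|^2-\rho\,(y^+)^2\big)-\int\rho\,R(y^+). \tag{2}$$

The first term is coercive, and $sR'(s)\ge3R(s)$ for $s\ge0$. With Trudinger's inequality, this gives the mountain pass geometry and the Palais–Smale condition. The resulting critical point $y\neq0$ satisfies $-\Delta y=\rho(e^{y^+}-1)\in L^2$. Hence $y>0$, $y\in C_0$, and $u_\lambda+y$ is a second solution. ∎

### 2.2. Consequences of symmetry

From now on $\Omega$ is as in Theorem 1. The two lines meet, since $\Omega$ is bounded, and we take their intersection as the origin. If their angle is an irrational multiple of $\pi$, then $\Omega$ is a disc, and we replace them by perpendicular lines.

The two reflections thus generate a dihedral group $G$ of order $2n$, with $n\ge2$. Each reflection in $G$ is conjugate to a generator, so $\Omega$ is Steiner symmetric about all $n$ axes. The axes cut the plane into open *sectors* of angle $\pi/n\le\pi/2$.

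The letter $e$, when used as a vector, denotes a unit normal to an axis. Put $\Omega_e=\{x\in\Omega:x\cdot e>0\}$. Both $\Omega$ and $\Omega_e$ are simply connected domains.

We use the moving plane theorem of [GNN], in the form proved in [BN] without boundary regularity. It states that on a bounded Steiner symmetric domain, a positive Dirichlet solution of $-\Delta u=F(u)$, with $F$ locally Lipschitz, is symmetric and has strictly negative derivative in the direction away from the axis. Thus every solution of (1) is $G$-invariant and

$$\partial_eu<0\quad\text{in }\Omega_e. \tag{3}$$

In particular, $0\in\Omega$ is the only critical point of $u$. For $0<t<u(0)$ the set

$$D_t=\{u>t\}\Subset\Omega$$

is therefore connected, Steiner symmetric about each axis, and bounded by an analytic Jordan curve. These sets exhaust $\Omega$ as $t\downarrow0$.

**Lemma 4.** *If $u$ is a solution and $0\ne\psi\in H_0^1(\Omega_e)$, then $Q_u(\psi)>0$.*

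*Proof.* The function $\zeta=-\partial_eu$ is a positive solution of the linearized equation in $\Omega_e$. Picone's identity for test functions, followed by approximation, gives

$$Q_u(\psi)\ge\int_{\Omega_e}\zeta^2\,|\nabla(\psi/\zeta)|^2 .$$

Suppose $Q_u(\psi)=0$. Then $\zeta$ is a multiple of $\psi$, so it is a Dirichlet eigenfunction of $\Omega_e$ and belongs to $C_0(\Omega_e)$.

Consider the discs $B_s=B(se,\delta-\varepsilon s)$, where $\overline{B_0}\subset\Omega$ and $0<\varepsilon<\delta/\operatorname{diam}\Omega$. Let $s>0$ be the first value at which $\overline{B_s}$ meets $\partial\Omega$, say at $x_0$. Differentiating $|x_0-se|-(\delta-\varepsilon s)$ in $s$ shows that the outer normal $\nu_0$ of $B_s$ at $x_0$ satisfies $\nu_0\cdot e\ge\varepsilon$.

Hopf's lemma in $B_s$ now gives $u(x_0-re)\ge cr$ for small $r>0$. But

$$u(x_0-re)=\int_0^r\zeta(x_0-r'e)\,dr'=o(r),$$

a contradiction. ∎

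**Lemma 5.** *Let $w$ be the difference of two distinct solutions with the same $\lambda$, or a nonzero element of the Dirichlet kernel of $-\Delta-\lambda e^u$ at a solution $u$. Then $w$ has one strict sign outside a compact subset of $\Omega$.*

*Proof.* The function $w$ is $G$-invariant. For a kernel element this follows by applying Lemma 4 to its odd part with respect to each axis.

Let $N$ be a nodal domain of $w$. Then $w1_N\in H_0^1(N)$ and $Q_u(w1_N)\le0$. In the first case we take $u$ to be the solution that is larger on $N$, and use convexity of the exponential. The Faber–Krahn inequality bounds $|N|$ from below, so there are finitely many nodal domains.

By Lemma 4, $N$ meets every axis, and hence is $G$-invariant. Join a point of $N\setminus\{0\}$ to its rotation through $2\pi/n$ by a path in $N\setminus\{0\}$, and concatenate the $n$ rotated copies. This gives a closed curve $\gamma_N\subset N$ whose winding number about $0$ is congruent to $1$ modulo $n$, hence nonzero.

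Choose a Jordan domain $D\Subset\Omega$ containing all these curves. Suppose two distinct nodal domains $N,N'$ both meet the connected unbounded set $\mathbb C\setminus D$. Then $\gamma_N$ has winding number zero about every point of $N'$, and $\gamma_{N'}$ has winding number zero about every point of $N$.

Take a point of $\gamma_N\cup\gamma_{N'}$ closest to $0$, say on $\gamma_{N'}$. The segment from $0$ to this point misses $\gamma_N$. So $\gamma_N$ has nonzero winding number about it, a contradiction.

Thus, after a change of sign, $w\ge0$ in $\Omega\setminus\overline D$. There it is superharmonic, and by analyticity it vanishes on no open set. Hence it is strictly positive there. ∎

## 3. A function with positive real part

A dilation lets us assume $\lambda=8$ in Sections 3 and 4.

In this section, fix a solution $u$ and $D=D_t$, with outer normal $\nu$. Suppose $v\in C^\infty(\overline D)$ is $G$-invariant and

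$$\Delta v+8e^v=0,\quad v<u\quad\text{in }D,\qquad v=t\quad\text{on }\partial D. \tag{4}$$

Put $p=-\partial_\nu u$ and $q=-\partial_\nu v$. Hopf's lemma gives $p>q>0$.

**Lemma 6.** *Let $Y\in C^1(\overline D)$ be holomorphic in $D$. Let $W\in C^\infty(\overline D)$ equal $t$ on $\partial D$, and put $r=-\partial_\nu W$. Then*

$$\int_D(\Delta W+8e^W)\,J_Y[W]=\int_{\partial D}\Big[\big(\tfrac12r^2+8e^t\big)\,Y\cdot\nu-2r\operatorname{Re}Y'\Big]. \tag{5}$$

*Proof.* This is Pohozaev's identity for a conformal field. The Cauchy–Riemann equations give

$$\Delta W\;Y\cdot\nabla W=\operatorname{div}\big((Y\cdot\nabla W)\nabla W-\tfrac12|\nabla W|^2Y\big),\qquad e^WJ_Y[W]=\operatorname{div}(e^WY).$$

Green's formula gives $\int_DH\Delta W=-\int_{\partial D}Hr$ for harmonic $H\in C^\infty(\overline D)$. By uniform approximation this also holds for $H=\operatorname{Re}Y'$. Add the three contributions, using $\nabla W=-r\nu$ on $\partial D$. ∎

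Apply (5) to $u$ and to $v$ and subtract. For every such $Y$ we get

$$\int_{\partial D}(p-q)\big[(p+q)\,Y\cdot\nu-4\operatorname{Re}Y'\big]=0. \tag{6}$$

Call $Y$ *equivariant* if $Y\circ\sigma=\sigma\circ Y$ for all $\sigma\in G$.

**Lemma 7.** *Let $Y\in C^1(\overline D)$ be holomorphic and equivariant, with $\operatorname{Re}Y'>0$ in $D$. Then $Y\cdot\nu>0$ at every point of $\partial D$ off the axes.*

*Proof.* Let $x$ be such a point. Take any axis, with reflection $\sigma$ and with $e$ chosen so that $x\cdot e>0$. By (3), the open segment from $\sigma x$ to $x$ lies in $D$. Since $\partial_e(Y\cdot e)=\operatorname{Re}Y'$,

$$2\,Y(x)\cdot e=\big(Y(x)-Y(\sigma x)\big)\cdot e=\int_{[\sigma x,x]}\operatorname{Re}Y'\,ds>0.$$

Also $\nu(x)\cdot e>0$ by (3). This holds for every axis, so $Y(x)$ and $\nu(x)$ lie in the same open sector as $x$. The angle of that sector is at most $\pi/2$. ∎

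**Lemma 8.** *There is an equivariant holomorphic $X\in C^\infty(\overline D)$ with*

$$|X|\le1,\qquad X'(0)=2\sinh\frac{u(0)-v(0)}4, \tag{7}$$

$$4\operatorname{Re}X'=(p+q)\,X\cdot\nu\quad\text{on }\partial D. \tag{8}$$

*Proof.* By Liouville's representation theorem, $u=2\log f^\sharp$ and $v=2\log g^\sharp$ in $D$, where $f$ and $g$ are locally univalent meromorphic functions, unique up to rotations of the sphere. Normalize them by $f(0)=g(0)=0$ and $f'(0),g'(0)>0$. For $\sigma\in G$, the map $\sigma^{-1}\circ f\circ\sigma$ has the same spherical derivative and normalization as $f$. So $f$ is equivariant, and likewise $g$.

Define

$$a=(f')^{-1/2},\quad b=fa,\qquad A=(g')^{-1/2},\quad B=gA,$$

with $a(0),A(0)>0$. These functions are holomorphic, because $D$ is simply connected and the poles of $f$ and $g$ are simple. We have

$$|a|^2+|b|^2=e^{-u/2},\qquad ab'-a'b=1.$$

Apply $\partial_z$ to the first identity and solve the resulting linear system for $a',b'$:

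$$a'=-\tfrac12u_z\,a-e^{u/2}\,\bar b,\qquad b'=-\tfrac12u_z\,b+e^{u/2}\,\bar a. \tag{9}$$

The same formulas hold for $A,B,v$. By induction they bound all derivatives of $a,b,A,B$, so these functions are smooth on $\overline D$.

Put

$$X=Ab-aB=\frac{f-g}{\sqrt{f'g'}}.$$

This field is equivariant because $f$ and $g$ are. Cauchy–Schwarz gives $|X|\le e^{-(u+v)/4}\le1$. The value of $X'(0)$ follows from $f'(0)=e^{u(0)/2}$ and $g'(0)=e^{v(0)/2}$.

With $\Pi=a\bar A+b\bar B$, the formulas (9) give

$$X'=-\tfrac12(u_z+v_z)X+e^{u/2}\,\overline\Pi-e^{v/2}\,\Pi .$$

Taking real parts,

$$\operatorname{Re}X'=-\tfrac14X\cdot\nabla(u+v)+(e^{u/2}-e^{v/2})\operatorname{Re}\Pi.$$

On $\partial D$ the last term vanishes and $\nabla(u+v)=-(p+q)\nu$. This proves (8). ∎

**Proposition 9.** *The function $h=\operatorname{Re}X'$ is positive in $D$, and $X\cdot\nu\ge0$ on $\partial D$. Moreover,*

$$\int_Dh\le2\operatorname{diam}\Omega. \tag{10}$$

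*Proof.* Suppose that $h^-=\max(-h,0)$ does not vanish identically on $\partial D$. Its harmonic extension $H$ is then positive and $G$-invariant. Let $Y$ be the holomorphic function determined by

$$\operatorname{Re}Y'=H,\qquad Y(0)=0,\qquad\operatorname{Im}Y'(0)=0.$$

For $\sigma\in G$, the function $\sigma^{-1}\circ Y\circ\sigma$ satisfies the same conditions, so $Y$ is equivariant. Since $h^-$ is Lipschitz on the analytic curve $\partial D$, Privalov's theorem on conjugate functions gives $Y\in C^1(\overline D)$.

The harmonic function $\operatorname{Re}(X+Y)'$ has boundary values $h^+\ge0$ and is positive at $0$. Thus Lemma 7 applies to both $Y$ and $X+Y$. Using (8), at all but finitely many points of $\partial D$ we obtain

$$(p+q)\,Y\cdot\nu>(p+q)\max(0,-X\cdot\nu)=4h^-=4\operatorname{Re}Y'.$$

Since $p>q$, this contradicts (6).

So $h\ge0$ on $\partial D$. Then $h>0$ in $D$ by (7), and $X\cdot\nu\ge0$ by (8). Finally, $h=\partial_e(X\cdot e)$, and each line parallel to $e$ meets $D$ in at most one interval. The integral of $h$ over that interval is at most $2$, because $|X|\le1$. This gives (10). ∎

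We record the two identities in which this sign will be used. Let $\psi\in C^\infty(\overline D)$ vanish on $\partial D$, and put $\alpha=-\partial_\nu\psi$. Apply (5) with $Y=X$ to $u+\psi$ and to $u$, subtract, and use (8):

$$\int_D\big(\Delta(u+\psi)+8e^{u+\psi}\big)\,J_X[u+\psi]=\frac12\int_{\partial D}\alpha\,(\alpha+p-q)\,X\cdot\nu. \tag{11}$$

Replace $\psi$ by $s\psi$ and differentiate at $s=0$:

$$\int_D(\Delta\psi+8e^u\psi)\,J_X[u]=\frac12\int_{\partial D}\alpha\,(p-q)\,X\cdot\nu. \tag{12}$$

## 4. Uniqueness and nondegeneracy

**Proposition 10.** *For each $\lambda$, problem (1) has at most one unstable solution, and such a solution is nondegenerate.*

*Proof.* Suppose not. Then there are an unstable solution $u$ and a function $w\not\equiv0$ such that one of the following holds:

* **(A)** $u+w$ is another unstable solution;
* **(B)** $w\in H_0^1(\Omega)$ and $\Delta w+8e^uw=0$.

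By Lemma 5 we may assume $w>0$ outside a compact subset of $\Omega$. To arrange this, interchange the two solutions in case (A), or change the sign of $w$ in case (B).

Fix $\tau>0$ so small that $w>0$ on $\Omega\setminus D_\tau$ and $Q_u(\eta)<0$ for some $\eta\in C_c^\infty(D_\tau)$. We apply Section 3 on $D_t$ for $0<t<\tau/3$ and let $t\to0$. The positive constants $c,C$ below do not depend on $t$.

**Step 1: a second solution on $D_t$.** The function $u-t$ is an unstable solution of (1) on $D_t$ with parameter $8e^t$. Let $v-t$ be the minimal solution of that problem. Then $v$ is $G$-invariant, smooth on $\overline{D_t}$, and satisfies (4). By Lemma 3(a),

$$8\int(e^u-e^v)\eta^2\ge-Q_u(\eta)>0.$$

Hence $\max_{\overline{D_\tau}}(u-v)\ge c$. On $D_{\tau/3}$, the positive function $y=u-v$ solves $\Delta y+Vy=0$ with $0\le V\le8e^{u(0)}$. Harnack's inequality gives

$$u-v\ge c\quad\text{on }\overline{D_\tau}. \tag{13}$$

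Let $X,h,p,q$ be as in Section 3. By (7) and (13), $h(0)\ge c$.

**Step 2: correcting $w$ on $\partial D_t$.** Put $E_t=D_t\setminus\overline{D_\tau}$. Let $H_t$ be harmonic in $E_t$, equal to $w$ on $\partial D_t$ and to $0$ on $\partial D_\tau$. Since $w\in C_0(\Omega)$,

$$0\le H_t\le\delta_t:=\max_{\partial D_t}w\longrightarrow0.$$

Fix a smooth cutoff $\chi$ that vanishes near $\overline{D_\tau}$ and equals $1$ outside $D_{\tau/2}$. Then

$$\psi=w-\chi H_t$$

is smooth on $\overline{D_t}$ and vanishes on $\partial D_t$. The derivatives of $\chi$ are supported in a fixed compact subset of $E_{\tau/3}$. Interior estimates for $H_t$ therefore give

$$|\chi H_t|+|\Delta(\chi H_t)|\le C\delta_t\quad\text{in }D_t. \tag{14}$$

**Step 3: the boundary integrals stay away from zero.** Let $\Gamma_t$ be the Green function of $D_t$ with pole at $0$. Then $\omega=-\partial_\nu\Gamma_t$ is the density of harmonic measure at $0$. By domain monotonicity, $\Gamma_t\le C$ on $\partial D_\tau$.

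Both $w-H_t$ and $u-v$ are superharmonic in $E_t$, vanish on $\partial D_t$, and are at least $c$ on $\partial D_\tau$. By the maximum principle both are at least $c\,\Gamma_t$ in $E_t$. With $\alpha=-\partial_\nu\psi$, it follows that

$$\alpha\ge c\,\omega,\qquad p-q\ge c\,\omega\qquad\text{on }\partial D_t.$$

Since $h$ is harmonic and nonnegative,

$$\int_{\partial D_t}\sqrt{\alpha(p-q)}\;h\ge c\int_{\partial D_t}h\,\omega=c\,h(0)\ge c.$$

Green's formula and (10) give

$$\int_{\partial D_t}(p+q)\,h=8\int_{D_t}(e^u+e^v)\,h\le C.$$

By (8) and Cauchy–Schwarz,

$$\int_{\partial D_t}\alpha(p-q)\,X\cdot\nu=4\int_{\partial D_t}\frac{\alpha(p-q)}{p+q}\,h\ \ge\ \frac{4\big(\int_{\partial D_t}\sqrt{\alpha(p-q)}\,h\big)^2}{\int_{\partial D_t}(p+q)h}\ \ge\ c.$$

Also $\alpha^2X\cdot\nu\ge0$. So the right sides of both (11) and (12) are at least $c$.

**Step 4: the interior integrals tend to zero.** In case (A), put $W=u+\psi$. Since $u+w$ is a solution, (14) gives $|\Delta W+8e^W|\le C\delta_t$. Moreover,

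$$\int_{D_t}|\nabla W|^2=-\int_{D_t}(W-t)\,\Delta W\le C.$$

Together with $|X|\le1$ and (10), this gives $\int_{D_t}|J_X[W]|\le C$. So the left side of (11) is at most $C\delta_t$.

In case (B), (14) gives $|\Delta\psi+8e^u\psi|\le C\delta_t$, and in the same way $\int_{D_t}|J_X[u]|\le C$. So the left side of (12) is at most $C\delta_t$.

In either case $c\le C\delta_t$, which is false for small $t$. ∎

## 5. Proof of Theorem 1

**Part 1** follows from Lemma 3 and Proposition 10.

**Part 2.** Nondegeneracy is in Proposition 10. By the implicit function theorem and the exact count, $u_\lambda$ and $u^\lambda$ depend analytically on $\lambda\in(0,\lambda^*)$.

For $\lambda$ slightly below $\lambda^*$, Lemma 3(c) supplies two solutions close to $u^*$. These must be $u_\lambda$ and $u^\lambda$. Since $\mu_2(u^*)>\mu_1(u^*)=0$, we have $\mu_2(u^\lambda)>0$ for such $\lambda$. The function $\lambda\mapsto\mu_2(u^\lambda)$ is continuous and never vanishes. Hence

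$$\mu_1(u^\lambda)<0<\mu_2(u^\lambda)\qquad(0<\lambda<\lambda^*).$$

**Part 3.** Put $u=u^\lambda$ and $Z=1+\lambda\,\partial_\lambda u^\lambda$. Then $Z$ is $G$-invariant and

$$\Delta Z+\lambda e^uZ=0\ \text{ in }\Omega,\qquad Z=1\ \text{ on }\partial\Omega.$$

We must show $Z(0)<0$.

If $Z\ge0$, then $Z>0$, and Picone's identity gives $\mu_1(u)\ge0$, which is false. So $Z<0$ on some nodal domain $N\Subset\Omega$, and $Q_u(Z1_N)=0$. As in Lemma 5, $N$ contains a closed curve $\gamma$ with nonzero winding number about $0$.

Suppose $Z(0)\ge0$. By the strong maximum principle and analyticity, $Z$ is positive at points arbitrarily close to $0$. So some positive nodal domain $N'$ lies in the set where $\gamma$ has nonzero winding number. Since $\Omega$ is simply connected, $N'\Subset\Omega$. Then $Q_u$ vanishes on the two-dimensional subspace of $H_0^1$ spanned by $Z1_N$ and $Z1_{N'}$. This contradicts $\mu_2(u)>0$.

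Thus $\frac d{d\lambda}u^\lambda(0)<-1/\lambda$. In particular $u^\lambda(0)\to\infty$ as $\lambda\to0$.

On the minimal branch, $\partial_\lambda u_\lambda>0$ because $\mu_1(u_\lambda)>0$, and $u_\lambda\to0$ as $\lambda\to0$. At the turning point, Lemma 3(c) gives $u'(0)>0$ in $\Omega$ and $\lambda''(0)<0$. Hence $M=\max u$ is a global analytic parameter with range $(0,\infty)$. The only critical point of $\lambda(M)$ is the turning point, and it is a nondegenerate maximum. ∎

## 6. Proof of Proposition 2

Let $\Omega=(-L,L)\times(-1,1)$ with $L\ge2$, and fix $0<a\le1$. Constants may depend on $a$ but not on $L$. Put

$$\lambda=\Lambda(a)=\frac{2a^2}{\cosh^2a},\qquad U(x)=2\log\frac{\cosh a}{\cosh(ax_2)}.$$

Then $-\Delta U=\lambda e^U\le2$ and $U\ge0$, so $u_\lambda$ exists and $u_\lambda\le U$. The Poincaré inequality in $x_2$ gives

$$\int(|\nabla\psi|^2-2\psi^2)\ge\Big(1-\frac8{\pi^2}\Big)\int|\nabla\psi|^2 \tag{15}$$

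whenever $\psi\in H^1$ vanishes on the long sides. In particular $\mu_1(u_\lambda)>0$, so $\lambda<\lambda^*$.

The function $d=U-u_\lambda$ solves $-\Delta d=Vd$ with $0\le V\le2$. Test this equation with $d-U\,(|x_1|-L+1)^+\in H_0^1$ and use (15). This gives $\|\nabla d\|_2\le C$. Hence $\lambda\int(e^U-e^{u_\lambda})\le2\int d\le C\sqrt L$.

By Theorem 1, $y=u^\lambda-u_\lambda$ is the mountain pass point of (2). The ray through a fixed nonnegative test function supported in $(-1,1)^2$ shows that $I(y)\le C$. Also

$$I(y)=I(y)-\tfrac13I'(y)y\ge\tfrac16Q_{u_\lambda}(y).$$

So $\|\nabla y\|_2\le C$ by (15). Splitting the integral at $y=1$ gives

$$\int\rho(e^y-1)\le C\int y+\int\rho(e^y-1)y=C\int y+\|\nabla y\|_2^2\le C\sqrt L.$$

Therefore both $u=u_\lambda$ and $u=u^\lambda$ have the mass and Dirichlet integral of $U$ to leading order:

$$m(u)=8aL\tanh a+O(\sqrt L),\qquad\int|\nabla u|^2=16a^2L\Big(1-\frac{\tanh a}a\Big)+O(\sqrt L).$$

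For both solutions, as $L\to\infty$,

$$L\,\mathbb E(u)\longrightarrow\mathcal E(a):=\frac{1-a^{-1}\tanh a}{8\tanh^2a}.$$

We have $\mathcal E(0+)=1/24$ and $\mathcal E(1)>1/20$. Fix $a$ so small that $\mathcal E(a)<\mathcal E(1)$ and $\Lambda(a)<\Lambda(1)$. The solutions $u_{\Lambda(a)}$, $u_{\Lambda(1)}$, $u^{\Lambda(a)}$ occur in this order on the curve. For large $L$, the middle one has strictly the largest energy. ∎
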